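# Spectral Asymptotics for Fractional Laplacians in Rough Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the restricted fractional Laplacian of any order $m>0$ we prove Weyl's law with a sharp remainder in every open set of finite measure. We prove two-term asymptotics, under the non-periodicity condition, in a class of domains of finite perimeter containing all Lipschitz domains. For a large class of piecewise algebraic domains we prove the non-periodicity condition itself. The results appear to be new also for the ordinary Laplacian.

Ivrii [I16] obtained two-term asymptotics for these operators when the boundary is $C^\infty$ and periodic billiard trajectories have measure zero. We remove the smoothness assumption (Theorems 2.5 and 5.1). We remove the dynamical assumption for the domains of Theorem 5.2, but not in general. Instead of solving a wave equation, we damp the operator near the boundary and compute a determinant. Earlier work is discussed in the Comments.

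## 1. Problem set-up

Let $d\ge2$, $m>0$, and let $X\subset\mathbb R^d$ be open with $|X|<\infty$. The metric is Euclidean throughout. The operator $\Lambda_{m,X}$ in $L^2(X)$ is defined by closing the form $\langle|D|^mu,u\rangle$ on $C_0^\infty(X)$, and $N(\lambda)$ counts its eigenvalues below $\lambda$. Put
$$h=\lambda^{-1/m},\qquad X_h=\{x:\operatorname{dist}(x,X^c)>h\},\qquad \kappa_0=(2\pi)^{-d}\varpi_d|X|,$$
where $\varpi_d$ is the volume of the unit ball.

We call $X$ *regular* if it is bounded, has finite perimeter, and
$$\lim_{h\to0}h^{-1}|X\setminus X_h|=\operatorname{Per}X.\tag{1.1}$$
We write $Y$ for the reduced boundary, $dS$ for its surface measure, $\nu$ for the inner normal, and $\mathbb S$ for the unit sphere.

**Remark 1.1.** (i) Bounded Lipschitz domains are regular [ACV].

(ii) Billiards in a regular domain are defined almost everywhere. By the slicing theorem ([V]; see also [AFP, §3.11]), almost every oriented line meets $X$, up to a null set, in finitely many *chords* with disjoint closures. Their ends are the points of $Y$ on the line, and the line enters or leaves there according to the sign of $\omega\cdot\nu\neq0$, where $\omega$ is its direction.

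By the area formula, $|\omega\cdot\nu|\,dS\,d\omega$ gives the same measure on chords whichever end is used to label them. Hence specular reflection defines an invertible measure-preserving map on chords. The *non-periodicity condition* says that its periodic points have measure zero.

The second coefficient will be explicit. For a positive radial function $r$ set
$$\vartheta[r](k)=\frac k\pi\int_0^\infty\log\frac{r(\sqrt{1+t^2-k^2})}{r(1)}\;\frac{dt}{k^2-t^2},\qquad 0<k\le1,$$
$$\kappa[r]=\frac{\operatorname{Per}X}{(2\pi)^{d-1}}\int_{\xi'\in\mathbb R^{d-1},\,|\xi'|<1}\Big(\frac1\pi\vartheta[r]\big(\sqrt{1-|\xi'|^2}\big)-\frac14\Big)d\xi',$$
and
$$\kappa_{1,m}=\kappa[r_m],\qquad r_m(\xi)=\frac{|\xi|^m-1}{|\xi|^2-1}.\tag{1.2}$$
For $m=2$ we have $\vartheta=0$, which gives Weyl's coefficient.

## 2. Preliminary analysis

### 2.1. Reduction to a model

A function of $\xi$ also denotes its Fourier multiplier, and $L=-\Delta-1$. A *model* is a real radial $\gamma\in C_0^\infty(\mathbb R^d)$ such that $p=|\xi|^2-1+\gamma^2>0$ everywhere. For a measurable $\Omega$ of finite measure, let $n(\Omega)$ count the eigenvalues greater than $1$ of the trace class operator
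$$K_0=p^{-1/2}\gamma1_\Omega\gamma p^{-1/2}.$$
Equivalently, $n(\Omega)$ is the negative index on $L^2(\Omega)$ of the form with symbol $1-\gamma^2/p=(|\xi|^2-1)/p$.

**Lemma 2.1.** *For each small $b>0$ there are two models, independent of $X$ and $\lambda$, such that*
$$n_2(h^{-1}X_{bh})\le N(\lambda)\le n_1(h^{-1}X).$$
*Moreover $\vartheta[1/p_i]\to\vartheta[r_m]$ uniformly as $b\to0$, for $i=1,2$.*

*Proof.* Choose the following functions.

- A smooth nondecreasing $\Theta$ with $\Theta(t)\le t$, $\Theta(t)=t$ for $t\le\frac12$, $\Theta=1$ for $t\ge2$, and $\sqrt{1-\Theta}$ smooth.
- A radial $0\le J\in C_0^\infty(B(0,\frac12))$ of integral $1$. Put $j(\xi)=\int J(x)e^{-ibx\cdot\xi}dx$.
- Smooth radial $a^-\le|\xi|^m-1\le a^+$ that coincide for $|\xi|\ge b$ and differ by at most $b^m$.
- A smooth radial $\zeta>0$ with $j^2\le\zeta\le1$, equal to $j^2$ for $|\xi|\le2$ and to $1$ for $|\xi|\ge3$.

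With $c=\max(1/b,\,2\sup j^2a^+)$ put $a_1=c\,\Theta(a^-/c)$ and $a_2=c\,\Theta(\zeta a^+/c)$. Then
$$a_1\le|\xi|^m-1,\qquad a_2\ge j^2(|\xi|^m-1).$$
The formulas $p_i=c(|\xi|^2-1)/a_i$ and $\gamma_i=\sqrt{p_i}\sqrt{1-a_i/c}$ define models.

After scaling, $N(\lambda)$ is the negative index of $|\xi|^m-1$ on $h^{-1}X$. This gives the upper bound. The lower bound follows since $j(D)$ maps $L^2(h^{-1}X_{bh})$ into the form domain.

Finally, $c/p_i\to r_m$ locally uniformly and in $C^1$ near $\mathbb S$, and $|\log(c/p_i)|\le C\log(2+|\xi|)$. Dominated convergence gives the last claim. ∎

### 2.2. Resolvent estimates

Fix a model and a set $\Omega$ with $0<|\Omega|<\infty$. Constants in this section do not depend on $\Omega$. Fix a radial $\chi\in C_0^\infty$ with $0\le\chi\le1$ and $\chi=1$ on $\operatorname{supp}\gamma$. Let $\phi=c\langle x\rangle^{-2d-2}$ have integral $1$. For $0<s\le1$ put
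$$\rho_s=1_{\Omega^c}*s^d\phi(s\,\cdot),\qquad\rho=\rho_1,\qquad w=\rho(1-\rho),\qquad w_0=|\rho-1_{\Omega^c}|,$$
$$M=\sup_{|y|\le1}|\Omega\,\triangle\,(\Omega+y)|.$$
Since $|\Omega\triangle(\Omega+y)|\le(1+|y|)M$, we have
$$\int\rho_s(1-\rho_s)+\int_\Omega\rho_s\le CM/s.\tag{2.1}$$
Also $|\partial^\alpha\rho_s|\le C_\alpha s^{|\alpha|}\min(\rho_s,1-\rho_s)$ for $\alpha\neq0$.

A weight $k>0$ is *temperate* if $k(x)\le C\langle x-x'\rangle^Ck(x')$. The weights $\rho_s$, $1-\rho_s$ and $w$ are temperate, uniformly in $s$. We use the following notation.

- $\|u\|_k^2=\int k|u|^2$.
- $T=\mathcal O(k)$ means that the kernel of $T$ is bounded by $C_Nk(x)\langle x-x'\rangle^{-N}$ for every $N$.
- $V\prec k$ means $\int_{B(x,1)}|V|\le Ck(x)$. Thus $1_{\Omega^c}\prec\rho$, $1_\Omega\prec1-\rho$ and $w_0\prec w$.
- $T_x=T^*\delta_x$, so that $(Tu)(x)=\langle u,T_x\rangle$.

If $k$ is temperate, $V\prec k$ and $T,T'=\mathcal O(1)$, then $\|Tu\|_{|V|}\le C\|u\|_k$ and $TVT'=\mathcal O(k)$.

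We also need the norms
$$\|u\|_{\mathcal M}^2=\sup_{x,\;R\ge1}R^{-1}\int_{B(x,R)}|u|^2,\qquad\|v\|_*=\sup_{u\in L^2,\ \|u\|_{\mathcal M}\le1}|\langle v,u\rangle|.$$
Operators of class $\mathcal O(1)$ are bounded for $\|\cdot\|_{\mathcal M}$. A dyadic decomposition gives
$$\|v\|\le\|v\|_*\le CR^{1/2}\|\langle(x-x_0)/R\rangle v\|\qquad(R\ge1).\tag{2.2}$$

For bounded $V$ with $\operatorname{Im}V\le0$ and for $0<\eta\le1$ set
$$A=L-i\eta+\gamma V\gamma,\qquad G=A^{-1},\qquad g(x)=\langle G\gamma_x,\gamma_x\rangle.$$
Note that $\chi$ commutes with $G$. We call $V$ *admissible* with a temperate weight $\sigma$ if $|V|+\sigma\le C$, $V\prec\sigma$, and, for all $u\in H^2$ and all $\eta$,
$$\|\gamma u\|_\sigma^2\le C\big(|\operatorname{Im}\langle Au,u\rangle|+\|Au\|^2\big).\tag{2.3}$$

**Lemma 2.2.** *If $V$ is admissible, then*
$$\|Gv\|_{\mathcal M}+\|Gv\|_\sigma\le C\|v\|_*,$$
*where $C$ depends only on the model and the admissibility constants. The same holds for $G^*$. In particular the kernel of $\chi G\chi$ is bounded by $C$.*

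*Proof.* Let $u=Gv$ and $B=\|v\|_*\|u\|_{\mathcal M}+\|v\|_*^2$. By (2.3), $\|\gamma u\|_\sigma^2\le CB$.

Choose finitely many real $\psi_j\in C_0^\infty(\{\gamma\ne0\})$ and unit vectors $e_j$ such that $\sum\psi_j^2=\gamma^2$ near $\mathbb S$ and $\xi\cdot e_j\ge\frac12$ on $\operatorname{supp}\psi_j$. Let $\beta$ be a real Schwartz function on $\mathbb R$ with spectrum in $[-\frac14,\frac14]$ and $\beta\ge1$ on $[-1,1]$. For $t\in\mathbb R$ put
$$\beta_t=\beta(x\cdot e_j-t),\qquad\theta=\int_{x\cdot e_j-t}^\infty\beta^2,\qquad Q=\psi_j\theta\psi_j\ge0.$$
Then $[L,\theta]=2i\beta_t(e_j\cdot D)\beta_t$, and $\beta_t\psi_ju$ has spectrum in $\{\xi\cdot e_j\ge\frac14\}$. Since $Lu=v+i\eta u-\gamma V\gamma u$,
$$\tfrac14\|\beta_t\psi_ju\|^2\le-\operatorname{Im}\langle Lu,Qu\rangle\le|\langle v,Qu\rangle|+\operatorname{Im}\langle V\gamma u,\gamma Qu\rangle.\tag{2.4}$$
Both $\gamma u$ and $\gamma Qu$ are images of $\gamma u$ under operators of class $\mathcal O(1)$. So the right side is at most $CB$, uniformly in $t$. Covering a ball of radius $R$ by $O(R)$ unit slabs gives $\|\psi_ju\|_{\mathcal M}^2\le CB$. Also $\|\psi_ju\|_\sigma^2\le C\|\gamma u\|_\sigma^2\le CB$.

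The remaining part $u_0=u-\sum(\psi_j/\gamma^2)\psi_ju$ has spectrum away from $\mathbb S$. Hence
$$\|u_0\|^2\le C\|v-\gamma V\gamma u\|^2\le CB.$$
Thus $\|u\|_{\mathcal M}^2+\|u\|_\sigma^2\le CB$, which proves the estimate. Complex conjugation interchanges $G$ and $G^*$. ∎

When $V-V_\infty\in L^1$ for a constant $V_\infty$, we write $A_\infty,G_\infty,g_\infty$ for the objects attached to $V_\infty$. The next lemma gains a power of $s$. This gain is what removes the usual logarithm from the remainder.

**Lemma 2.3.** *For $V=-is\rho_s$ and $V_\infty=-is$,*
$$|g(x)-g_\infty|\le Cs^{1/4}(1-\rho_s(x)).$$

*Proof.* Take $x=0$. The potential is admissible with $\sigma=s\rho_s$, uniformly in $s$. Let $u=G\gamma_0$ and $f=\psi_ju$. The proof of Lemma 2.2 shows that $f$ has bounded $L^2$ norm on unit slabs orthogonal to $e_j$.

We return to (2.4) with $t\le0$. The first term on the right is $O(\langle t\rangle^{-2})$. The second equals
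$$-\int\sigma\theta|\gamma f|^2-\operatorname{Re}\langle[\psi_j,\sigma]\gamma u,\gamma\theta f\rangle-\operatorname{Re}\langle\sigma\gamma f,[\gamma,\theta]f\rangle.$$
This is at most $Cs$, because $[\psi_j,\sigma]=\mathcal O(s\sigma)$, $\sigma\le s$, and $[\gamma,\theta]=\mathcal O(\langle x\cdot e_j-t\rangle^{-2})$. Summing over slabs,
$$s\int_{x\cdot e_j\le0}\langle sx\rangle^{-2}|\psi_ju|^2\le Cs,\qquad s\int\langle sx\rangle^{-2}|u|^2\le C.\tag{2.5}$$

Let $u^*=G_\infty^*\gamma_0$, the complex conjugate of $G_\infty\gamma_0$. Apply the same argument to $V_\infty$, $\psi_j(-\xi)$ and $-e_j$. It gives the first bound of (2.5) for $\psi_ju^*$ on $\{x\cdot e_j\ge0\}$.

The derivatives of order $k$ of $\widehat{u^*}$ are $O((||\xi|^2-1|+s)^{-1-k})$. So Plancherel's theorem gives $s\int\langle sx\rangle^{N}|u^*|^2\le C_N$ for every $N$. By Cauchy–Schwarz,
$$s\int_{x\cdot e_j\ge0}\langle sx\rangle^N|\psi_ju^*|^2\le C_Ns^{1/2}.\tag{2.6}$$

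Put $q=1-\rho_s$, so that $q(x)\le Cq(0)\langle sx\rangle^{2d+2}$. The resolvent identity gives $g(0)-g_\infty=-is\langle\gamma q\gamma u,u^*\rangle$, and
$$\gamma q\gamma=\sum\psi_jq\psi_j+q\Big(\gamma^2-\sum\psi_j^2\Big)+\mathcal O(sq).$$
In the first sum, split space at $x\cdot e_j=0$ and use (2.5) and (2.6). The contribution is $O(s^{1/4}q(0))$. The second term contributes at most $Cs\|u_0\|\|qu^*\|=O(s^{1/2}q(0))$, and the third contributes $O(s\,q(0))$. ∎

### 2.3. The sharp remainder

For $V-V_\infty\in L^1$ define
$$\mathcal R_\eta(V)=\log\det(AG_\infty)+\frac{|\Omega|}{(2\pi)^d}\int\log\frac{|\xi|^2-1-i\eta+V_\infty\gamma^2}{|\xi|^2-1-i\eta}\,d\xi.$$
The logarithms are continued from $V=0$ within the convex set $\{\operatorname{Im}V\le0\}$. They extend continuously to $\eta=0$ wherever $A$ and $A_\infty$ remain invertible. Along a path of potentials,
$$\dot{\mathcal R}_\eta=\int\big(\dot Vg-\dot V_\infty g_\infty1_{\Omega^c}\big)dx.\tag{2.7}$$
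By the resolvent identity this equals $\operatorname{Tr}\Psi G$, where
$$\Psi=\gamma(\dot V-\dot V_\infty1_{\Omega^c})\gamma-\dot V_\infty\,\gamma1_{\Omega^c}\,\gamma G_\infty\gamma\,(V-V_\infty)\gamma.\tag{2.8}$$

Put $V^\tau=1_{\Omega^c}-i\tau w_0$ and $\mathcal W=(2\pi)^{-d}\varpi_d|\Omega|$. For $0<\tau\le1$ we join $0$ to $V^\tau$ by the path
$$V=-is\rho_s\quad(0<s\le1),\qquad\text{then}\qquad V=-i(1-t)\rho+tV^\tau\quad(0\le t\le1).\tag{2.9}$$

**Proposition 2.4.** *(i) Uniformly in $\eta$, we have $|\dot{\mathcal R}_\eta|\le Cs^{-3/4}M$ on the first leg of (2.9), and $|\dot{\mathcal R}_\eta|\le C_\tau M$ on the second.*

*(ii) At each fixed point of (2.9), $V$ is admissible with weight $\rho$. Moreover $V-V_\infty\prec1-\rho$, $\gamma G_\infty\gamma=\mathcal O(1)$ and $\Psi=\mathcal O(w)$, uniformly in $\eta$.*

*(iii) For $V=V^\tau$ the operator $A$ is invertible also at $\eta=0$, and there*
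$$\big|n(\Omega)-\mathcal W+\pi^{-1}\operatorname{Im}\mathcal R_0(V^\tau)\big|\le\tau\,|\operatorname{Tr}\gamma w_0\gamma G|.\tag{2.10}$$

*Proof.* We start with (ii). The symbol of $A_\infty$ does not vanish for $0\le\eta\le1$. On the second leg, for example, its imaginary part can vanish only where its real part equals $p$. Hence $\gamma G_\infty\gamma=\mathcal O(1)$.

On the first leg $\rho_s\asymp\rho$ for fixed $s$, so admissibility is clear. On the second leg
$$\gamma u=\gamma G_\infty Au-\gamma G_\infty\gamma(V-V_\infty)\gamma u,\qquad\rho|V-V_\infty|^2\le C\tau^{-1}|\operatorname{Im}V|.$$
These give (2.3), with constants uniform in $t$.

On both legs $|\dot V-\dot V_\infty1_{\Omega^c}|\le Cw_0$ and $V-V_\infty\prec1-\rho$. The second term of (2.8) is therefore both $\mathcal O(\rho)$ and $\mathcal O(1-\rho)$. Hence $\Psi=\mathcal O(w)$.

(i) On the second leg, $|\operatorname{Tr}\Psi\chi G\chi|\le C_\tau\int w$ by Lemma 2.2. On the first leg, $|\dot V|\le C\rho_s$ and $\int(\dot V-\dot V_\infty1_{\Omega^c})=0$. So $\dot{\mathcal R}_\eta=\int\dot V(g-g_\infty)$, and Lemma 2.3 and (2.1) apply.

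(iii) Let $K_1=p^{-1/2}\gamma w_0\gamma p^{-1/2}$. At $\eta=0$ we have $A=p^{1/2}(1-K_0-i\tau K_1)p^{1/2}$. A null vector of the middle factor lies in $\ker K_1\subset\ker K_0$, so it is zero. Thus $A$ is invertible.

Replace $V^\tau$ by $V^\tau+\delta1_\Omega$ with small $\delta>0$. This replaces $K_0$ by $K_0'=(1-\delta)K_0$, and $1-K_0'$ is invertible with $n(\Omega)$ negative eigenvalues. Let $t_j$ be the eigenvalues of $\tau K_1^{1/2}(1-K_0')^{-1}K_1^{1/2}$. Each negative eigenvalue of $1-K_0'$ contributes $-\pi$ to the argument of the determinant, so
$$\operatorname{Im}\mathcal R_0=\pi\mathcal W-\pi n(\Omega)-\sum\arctan t_j,\qquad\tau\operatorname{Tr}\gamma w_0\gamma G=\sum\frac{t_j+it_j^2}{1+t_j^2}.$$
Now use
$$\Big|\arctan t-\frac t{1+t^2}\Big|\le\frac\pi2\,\frac{t^2}{1+t^2}$$
and let $\delta\to0$. ∎

**Theorem 2.5.** *For every open $X\subset\mathbb R^d$ of finite measure and every $\lambda>0$,*
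$$|N(\lambda)-\kappa_0\lambda^{d/m}|\le C_{d,m}\,\lambda^{d/m}\,\big|\{x\in X:\operatorname{dist}(x,\partial X)\le\lambda^{-1/m}\}\big|.$$
*In particular the remainder is $O(\lambda^{(d-1)/m})$ whenever $|X\setminus X_h|=O(h)$.*

*Proof.* Take $\tau=1$. Proposition 2.4(i) gives $|\mathcal R_0(V^1)|\le CM$, and Lemma 2.2 gives $|\operatorname{Tr}\gamma w_0\gamma G|\le CM$. By (2.10), $|n(\Omega)-\mathcal W|\le CM$ for every $\Omega$ of finite measure.

Apply Lemma 2.1 with one fixed $b<1$. For both sets occurring there, $M$ and $|h^{-1}X\setminus\Omega|$ are at most $4h^{-d}|X\setminus X_h|$. ∎

The order of the remainder cannot be improved, as the cube shows for $m=2$.

## 3. Analysis near the boundary

From now on $X$ is regular, $b\ge0$ is fixed, and $\Omega=h^{-1}X_{bh}$. Thus $M\le Ch^{1-d}$, and constants may depend on $X$ and $b$. For the half-space $\{x\cdot\nu>0\}$ we have $\rho_s=\varrho(s\,x\cdot\nu)$. Here $\varrho'<0$, $\varrho(0)=\frac12$, and $\varrho(t)=O(t^{-d-2})$ as $t\to+\infty$.

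### 3.1. Blow-up

**Lemma 3.1.** *Put $z_h(y)=y/h+b\nu(y)$. Every sequence $h\to0$ has a subsequence along which $\Omega-z_h(y)\to\{x\cdot\nu(y)>0\}$ in $L^1_{\rm loc}$ for almost every $y\in Y$.*

*Suppose that $k_h\prec w$ uniformly, and that $k_h(z_h(y)+x)\to k(y,x\cdot\nu(y))$ in $L^1_{\rm loc}$ for almost every $y$. Then along this subsequence*
$$h^{d-1}\int k_h\,dx\to\int_Y\int_{\mathbb R}k(y,t)\,dt\,dS.$$

*Proof.* After averaging over unit balls we may assume that $|k_h|\le Cw$ and that the convergence is pointwise. Let $\psi=\langle x\rangle^{-d-1}$ and $\mathfrak m(x)=h^{1-d}\int_Y\psi(x-y/h)\,dS$. For any integrable $k$,
$$h^{d-1}\int k\,dx=\int_Y\int\frac k{\mathfrak m}(y/h+x)\,\psi(x)\,dx\,dS.\tag{3.1}$$

We use De Giorgi's theorem [AFP, §3.5]. At each $y\in Y$ the sets $h^{-1}(X-y)$ and their perimeter measures converge to those of the half-space, and $S(B(y,r))\le C_yr^{d-1}$. Hence
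$$\mathfrak m(y/h+x)\to\mathfrak m_0(x\cdot\nu):=\int_{\nu^\perp}\psi(x-x')\,dx'.$$

Let $b=0$. Poincaré's inequality on the balls $B_R=B(x,R)$, $R=1,2,4,\dots$, gives
$$w(x)\le C\sum_RR^{-2d-2}|B_R\cap\Omega||B_R\setminus\Omega|\le C\sum_RR^{-d-1}\operatorname{Per}(\Omega;B_R)\le C\mathfrak m(x).$$
Dominated convergence in (3.1) proves the lemma in this case.

Let $b>0$ and $E=h^{-1}(X\setminus X_{bh})$. The sets $E-y/h$ asymptotically contain the slab $\{0<x\cdot\nu<b\}$ in measure. By (1.1), $h^{d-1}|E|\to b\operatorname{Per}X$, and the slab alone contributes this much to (3.1). By Scheffé's lemma,
$$(1_E/\mathfrak m)(y/h+x)\to1_{\{0<x\cdot\nu<b\}}/\mathfrak m_0\quad\text{in }L^1(\psi\,dx\,dS).$$
This proves the first claim. It also shows that $E'=E\cap\{\mathfrak m<c\}$ has measure $o(h^{1-d})$ for small $c$. The weight $w$ exceeds that of $h^{-1}X$ by at most $1_E*\phi$, so $w\le C\mathfrak m+1_{E'}*\phi$. The integrands in (3.1) are therefore uniformly integrable. ∎

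All limits in $h$ below are taken along such a subsequence. The final limits do not depend on it.

### 3.2. The half-space

**Proposition 3.2.** *There are $C$ and $\tau_0>0$ such that for $0\le\tau\le\tau_0$, $0<\eta\le1$ and $V=V^\tau$,*
$$\limsup_{h\to0}h^{d-1}|\operatorname{Tr}\gamma w_0\gamma G|\le C,\qquad\limsup_{h\to0}h^{d-1}|\mathcal R_\eta(V^\tau)-\mathcal R_\eta(V^0)|\le C\tau.\tag{3.2}$$
*Moreover*
$$\lim_{\eta\to0}\lim_{h\to0}h^{d-1}\operatorname{Im}\mathcal R_\eta(V^0)=-\pi\kappa[1/p].\tag{3.3}$$

*Proof.* For fixed $\eta$, bounded $L^1_{\rm loc}$ convergence of potentials implies strong convergence of resolvents. So under blow-up $g$ converges to its half-space version.

In the half-space take the Fourier transform in the tangential variables. Only a bounded set of $\xi'$ contributes. With $\xi=(\xi_1,\xi')$ put
$$a=\frac{|\xi|^2-1-i\eta}{p-i\eta}=\frac{\xi_1^2+z^2}{\xi_1^2+1}\,c,\qquad z=\sqrt{|\xi'|^2-1-i\eta},\quad\operatorname{Re}z>0.$$
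The inverse Fourier transform of $\log a$ in $\xi_1$ is
$$\mathsf s(t)=\frac{e^{-|t|}-e^{-z|t|}}{|t|}+\mathsf s_c(t).$$
Here $\mathsf s_c$, the transform of $\log c$, is even. It is bounded and rapidly decreasing, uniformly for $0\le\eta\le1$, and it is real at $\eta=0$.

(a) Let $\Pi=1_{\{t>0\}}$. We have the Wiener–Hopf factorization $a=a_+a_-$, where $a_-(\xi_1)=a_+(-\xi_1)$ and
$$a_+^{-1}=\Big(1+\frac{1-z}{z+i\xi_1}\Big)\exp\big(-\widehat{\Pi\mathsf s_c}\big).$$
Thus $a_\pm^{-1}$ is convolution with $\delta$ plus a uniformly bounded function supported in $\pm[0,\infty)$. On the half-line, $(\Pi a\Pi)^{-1}=a_+^{-1}\Pi a_-^{-1}$ therefore has kernel $\delta(t-t')+O(1+\min(t,t'))$.

For $\tau=0$,
$$\gamma G\gamma=(1-a)+(1-a)\Pi(\Pi a\Pi)^{-1}\Pi(1-a),$$
so this operator has kernel $O(\langle t\rangle^{1/2}\langle t'\rangle^{1/2})$. Since $\int\langle t\rangle w_0\,dt<\infty$, the Neumann series gives the same bound for small $\tau$, uniformly in $\eta$. Lemma 3.1, applied to $w_0g$, proves the first bound in (3.2). The second follows by integrating in $\tau$.

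(b) Apply (2.7) to $V=v1_{\Omega^c}$, $0\le v\le1$. For fixed $\eta$ the resolvent identity gives $|g-g_\infty|\le C_\eta(1-\rho)$. By Lemma 3.1,
$$h^{d-1}\mathcal R_\eta(V^0)\to\frac{\operatorname{Per}X}{(2\pi)^{d-1}}\int Z(\xi')\,d\xi',\qquad Z=\int_0^1\!\!\int_{-\infty}^0(g-g_\infty)\,dt\,dv,$$
where $g$ and $g_\infty$ now refer to the half-line.

The same computation in one dimension, for $\Omega=(0,l)$ and $l\to\infty$, gives
$$\log\det(1_\Omega a1_\Omega)-l\,\mathsf s(0)\to2Z.$$
We use the Kac–Akhiezer formula [BS, Ch. 10]: if $a-1$ is Schwartz and $a$ has no zeros and winding number zero, then
$$e^{-l\mathsf s(0)}\det(1_\Omega a1_\Omega)\to\exp\int_0^\infty t\,\mathsf s(t)\mathsf s(-t)\,dt.$$
It applies for each $v$, and continuity in $v$ fixes the branch of the logarithm. By Frullani's integral,
$$2Z=\log\frac{(1+z)^2}{4z}+2\int_0^\infty(e^{-t}-e^{-zt})\mathsf s_c\,dt+\int_0^\infty t\,\mathsf s_c^2\,dt.$$

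The imaginary part is uniformly bounded. As $\eta\to0$ it tends to $0$ for $|\xi'|>1$. For $|\xi'|<1$ we have $z\to-ik$ with $k=\sqrt{1-|\xi'|^2}$, and
$$2\operatorname{Im}Z\to\frac\pi2-2\arctan k-\frac2\pi\,\mathrm{p.v.}\!\int_0^\infty\frac{k\log c}{k^2-\xi_1^2}\,d\xi_1=\frac\pi2-2\vartheta[1/p](k).$$
The last step uses $c=(\xi_1^2+1)/p$. In the principal value integral, $\log(\xi_1^2+1)$ contributes $-\pi\arctan k$ and constants contribute $0$. This proves (3.3). ∎

## 4. Reflection from the boundary

It remains to interchange the limits $h\to0$ and $\eta\to0$. This is the only place where non-periodicity is needed, and we assume it throughout the section.

### 4.1. Transport along billiards

Let $\pi_y$ be the orthogonal projection onto $\nu(y)^\perp$.

**Lemma 4.1.** *Let $c$ be real and measurable on $Y\times\mathbb S$, and let $\delta>0$. There are $f_1\in C_0^\infty(\mathbb R^d\times\mathbb S)$ with $|f_1|\le1$ and a real $\varphi_1\in C_0^\infty(\mathbb R^{2d})$ such that*
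$$\|\omega\cdot\nabla_yf_1\|_{L^2(X\times\mathbb S)}<\delta,\qquad\|f_1e^{ic}-e^{i\varphi_1(y,\pi_y\omega)}\|_{L^2(Y\times\mathbb S)}<\delta.$$

*Proof.* By Rokhlin's lemma, the aperiodic billiard map has arbitrarily high towers covering all but an arbitrarily small measure. Define a unimodular function $f_*$ on chords, successively up such a tower, so that $f_*e^{ic}$ takes the same value before and after each reflection. This relation fails only on a small set. Hence $f_*e^{ic}$ is close in $L^2(Y\times\mathbb S)$ to a unimodular Borel function of $(y,\pi_y\omega)$. Approximating its argument in measure gives $\varphi_1$.

Set $f_*=0$ on the lines having a gap shorter than $1/J$ between two chords. For large $J$ this is a small change on $Y\times\mathbb S$. On the other lines, interpolate linearly in the gaps and cut off outside. The result $\tilde f$ satisfies $|\tilde f|\le1$, and $\omega\cdot\nabla\tilde f$ is bounded and vanishes on $X\times\mathbb S$.

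Mollify first in $y$ and then in $\omega$. This gives smooth functions that converge to $\tilde f$ in $L^2$ together with their derivatives $\omega\cdot\nabla$. A subsequence converges uniformly on almost every line, hence almost everywhere on $Y\times\mathbb S$. Take $f_1$ far along it. ∎

### 4.2. Removing the damping

For a quantity $q$ depending on $\varepsilon,h,\eta,\eta'$ write
$$\operatorname{Lim}q=\limsup_{\varepsilon\to0}\ \limsup_{h\to0}\ \sup_{0<\eta,\eta'\le\varepsilon^2}h^{d-1}|q|.$$

**Theorem 4.2.** *Let $V$ be a fixed point of the path (2.9). Let $\Psi$ be either $\gamma w_0\gamma$ or the operator (2.8) at $\eta=0$. Then*
$$\operatorname{Lim}\operatorname{Tr}\Psi\big(G(\eta)-G(\eta')\big)=0.$$

*Proof.* We add an auxiliary layer of thickness $1/\varepsilon$. Non-periodicity will show that the trace does not depend on the strength of this layer. A strongly absorbing layer then makes $\eta$ irrelevant.

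**(a) Estimates.** Assume $h\le\varepsilon$. Put $W=\varepsilon\rho_\varepsilon$ and $U=W+h$, so that $\int_\Omega U\le Ch^{1-d}$ by (2.1). Let $A_\alpha$ and $G_\alpha$ correspond to the potential $V+\alpha W$.

For $\alpha$ in a fixed sector $|\alpha|\le-C\operatorname{Im}\alpha$ with $|\alpha|\varepsilon\le1$, this potential is uniformly admissible with weight $\rho+|\alpha|W$. Indeed,
$$|\operatorname{Im}\langle A_\alpha u,u\rangle|=|\operatorname{Im}\langle Au,u\rangle|+|\operatorname{Im}\alpha|\,\|\gamma u\|_W^2,\qquad\|Au\|^2\le2\|A_\alpha u\|^2+C|\alpha|\,\|\gamma u\|_W^2.$$

We compare two such resolvents at a time, denoted $G$ and $G'$. Let $I(v)$ be the largest of the norms $\|\chi Sv\|_w$ for $S=G,G',G^*,G'^*$. Lemma 2.2 gives $I(v)\le C\|v\|_*$.

For $T=\mathcal O(1)$ and $0\le k\prec\rho+|\alpha|W$, Fubini's theorem and Lemma 2.2 give
$$\int k\,I(T_x)^2dx\le\sum_S\int w(x')\,\|TS^*\chi_{x'}\|_k^2\,dx'\le Ch^{1-d}.\tag{4.1}$$
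Taking $k=1_{\Omega^c}$, and using $I(T_x)\le C$ on $\Omega$, we obtain
$$\int U\,I(T_x)^2dx\le Ch^{1-d}.\tag{4.2}$$

Next let $e(\xi)$ range over a bounded subset of $C_0^\infty$, and let $\delta>0$. We claim that
$$I(e(D)\delta_x)\le C\|e\|_{L^2(\mathbb S)}+\delta+C'\big(\rho(x)^{1/2}+\varepsilon\big),\tag{4.3}$$
where only $C'$ depends on $\delta$ and on the subset. Write
$$e=e\,\zeta(R(|\xi|-1))+(|\xi|^2-1)e',$$
with $\zeta$ a cutoff equal to $1$ near $0$. By (2.2) and Plancherel's theorem, the first part has $*$-norm at most $C\|e\|_{L^2(\mathbb S)}+O(1/R)$. For the second part put $v=e'(D)\delta_x$ and use
$$G_\alpha Lv=v+G_\alpha\big(i\eta-\gamma(V+\alpha W)\gamma\big)v,$$
and likewise for the adjoints. This proves (4.3).

**(b) An intertwining inequality.** Let $\tilde\chi\in C_0^\infty$, $0\le\tilde\chi\le1$, equal $1$ on $\operatorname{supp}\chi+B(0,1)$. Consider a symbol $f(y,r,\xi)$, $0\le r\le1$, that is smooth with bounded derivatives, compactly supported in $\xi$, and satisfies $|f|\le5$. Assume that
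$$f(y,\tfrac12,\xi)=\tilde\chi(\xi)e^{i\varphi(y,\xi)},\qquad\varphi=\varphi_1\big(y,\ \xi-(\xi\cdot\nu_1(y))\nu_1(y)\big).\tag{4.4}$$
Here $\varphi_1$ is real and smooth, and $\nu_1$ is a smooth vector field with $|\nu_1|\le1$, both compactly supported.

Let $F$ be the left quantization of $f(hx,\rho_\varepsilon(x),\xi)$. The standard semiclassical $L^2$ bound gives $\|F\|\le C_d$ for small $\varepsilon$. Put $\mathcal E=A'F-FA$, where $A=G^{-1}$ and $A'=G'^{-1}$. Then $FG-G'F=G'\mathcal EG$.

Let $\tilde w\asymp w^{1/2}$ be the convolution of $w^{1/2}$ with a fixed nonnegative Schwartz function of integral $1$ with spectrum in $B(0,1)$. Set
$$\Psi'=\Psi\tilde w^{-1}F^*\tilde w\chi.$$
Multiply the identity above by $\Psi'\chi^2$ and take traces:
$$\operatorname{Tr}(\Psi'\chi^2F\,\chi G\chi)-\operatorname{Tr}(F\Psi'\,\chi G'\chi)=\int\langle\Psi'\chi G'\chi_x,\chi G^*\mathcal E_x\rangle\,dx.$$
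The operator $\tilde w^{-1}\Psi\tilde w^{-1}$ is bounded. Hence the right side is at most $C\int I(\chi_x)I(\mathcal E_x)\,dx$, with $C$ independent of $f$.

The operators $\Psi'\chi^2F-\Psi$ and $F\Psi'-\Psi$ are $\mathcal O(w)$. Compute the $L^1$ norms of their kernels by Lemma 3.1, and then let $\varepsilon\to0$. This replaces $\Omega$ by a half-space and $F$ by $\tilde\chi e^{i\varphi(y,D)}$.

If $\nu_1(y)=\nu(y)$, then $e^{i\varphi(y,D)}$ is a tangential multiplier. It commutes with $\Psi$ and $\tilde w$, and $\tilde\chi\tilde w\chi=\tilde w\chi$, so both limits vanish. In general they are $\mathcal O(|\nu_1(y)-\nu(y)|\,w)$. Since $\chi G\chi$ and $\chi G'\chi$ have bounded kernels,
$$\operatorname{Lim}\operatorname{Tr}\Psi(G-G')\le C\operatorname{Lim}\int I(\chi_x)I(\mathcal E_x)\,dx+C_{\varphi_1}\|\nu_1-\nu\|_{L^2(Y)}.\tag{4.5}$$

**(c) Real shifts of $\alpha$.** Let $\operatorname{Im}\alpha<0$ and $\mu\in\mathbb R$. Take $G=G_\alpha$ and $G'=G_{\alpha+\mu}$, with the same $\eta$. We show that the left side of (4.5) vanishes.

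The $x$-derivatives of the symbol of $F$ are $O(U)$, and its second derivatives are $O(\varepsilon U)$. Hence
$$\mathcal E=\operatorname{Op}(E)+T+\mathcal O(\varepsilon U+\varepsilon\rho),\qquad E=(-2i\,\xi\cdot\nabla_x+\mu\gamma^2W)\,f(hx,\rho_\varepsilon(x),\xi).$$
Here $T(x,x')$ is the kernel at $(x,x')$ of the commutator of $\gamma V\gamma$ with the Fourier multiplier obtained by freezing the symbol of $F$ at $x$. We estimate the three contributions to (4.5).

The remainder $\mathcal O(\varepsilon U+\varepsilon\rho)$ contributes nothing, by (4.1) and (4.2).

Since $V\prec\rho$ and $V-V_\infty\prec1-\rho$, we have $T=\mathcal O(w)$. Also $T_x=\chi T_x$, so $I(T_x)\le C\|T_x\|_{L^1}$. The blow-up argument of (b) bounds the contribution of $T$ by $C_{\varphi_1}\|\nu_1-\nu\|_{L^2(Y)}$.

For $\operatorname{Op}(E)$, the integral over $\Omega^c$ is $O(\varepsilon h^{1-d})$ by (4.1). On $\Omega$ apply (4.3) to $\bar E(x,\cdot)/U(x)$. Cauchy–Schwarz gives $\int_\Omega U\rho^{1/2}\le C\varepsilon^{1/2}h^{1-d}$, and $\delta$ in (4.3) is arbitrary. So the contribution is at most $C\operatorname{Lim}\int_\Omega\|E(x,\cdot)\|_{L^2(\mathbb S)}dx$. By dominated convergence and Lemma 3.1, this is at most a constant independent of $f$ times
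$$\int_X\|\omega\cdot\nabla_yf(y,0,\omega)\|\,dy+\int_Y\!\int_0^\infty\big\|\big(-2i(\omega\cdot\nu)\partial_t+\mu'\varrho(t)\big)f(y,\varrho(t),\omega)\big\|\,dt\,dS.\tag{4.6}$$
The norms are in $L^2(\mathbb S)$, and $\mu'=\mu\gamma^2|_{\mathbb S}$.

Given $\delta\in(0,1)$, make the following choices in order.

1. A smooth real $\mathcal Q$ on $[0,1]$ with $\mathcal Q(0)=0$ and $\int_0^\infty|2\partial_t\mathcal Q(\varrho(t))+\mu'\varrho(t)|\,dt<\delta$. This is possible because $\varrho$ is integrable on $(0,\infty)$ and maps it diffeomorphically onto $(0,\frac12)$.
2. A real $\ell\in C_0^\infty(\mathbb R^d\times\mathbb S)$ with $\|(\omega\cdot\nu)\ell-1\|_{L^2(Y\times\mathbb S)}<\delta$.
3. Functions $f_1,\varphi_1$ from Lemma 4.1, with $c=\mathcal Q(\frac12)\ell$.
4. A field $\nu_1$ so close to $\nu$ in $L^2(Y)$ that all terms $C_{\varphi_1}\|\nu_1-\nu\|$ are below $\delta$ and $\|e^{i\varphi}-f_1e^{ic}\|_{L^2(Y\times\mathbb S)}<2\delta$.

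Extend $f_1$ and $\ell$ smoothly in $\xi$, keeping $|f_1|\le1$ and $\ell$ real, and set
$$f=\tilde\chi\Big(f_1e^{i\mathcal Q(r)\ell}+2r\big(e^{i\varphi}-f_1e^{ic}\big)\Big).$$
This satisfies (4.4) and $|f|\le5$.

The first integral in (4.6) is $O(\delta)$ by choice 3. In the second integral, the first summand of $f$ gives an integrand bounded in modulus by
$$|2(\omega\cdot\nu)\ell\,\partial_t\mathcal Q(\varrho)+\mu'\varrho|,$$
which contributes $O(\delta)$ by choices 1 and 2. The other summand contributes $O(\delta)$ by choice 4. The constants do not depend on the choices. Therefore
$$\operatorname{Lim}\operatorname{Tr}\Psi(G_\alpha-G_{\alpha+\mu})=0.\tag{4.7}$$

**(d) Arbitrary $\alpha$.** The functions $\alpha\mapsto h^{d-1}\operatorname{Tr}\Psi G_\alpha$ are holomorphic and locally uniformly bounded in the lower half-plane.

Suppose that $\operatorname{Lim}\operatorname{Tr}\Psi(G_{\alpha_1}-G_{\alpha_2})>0$ for two points of this half-plane. By a diagonal choice, there is a sequence $(\varepsilon,h,\eta)$ that witnesses this, and along which the normalized differences in (4.7) tend to zero for $\alpha=-i$ and all rational $\mu$. By Montel's theorem a subsequence converges to a holomorphic function. The limit is constant, which is a contradiction.

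On the segment $[0,-i]$, (4.2) gives
$$|\partial_\alpha\operatorname{Tr}\Psi G_\alpha|\le C\int W\,I(\gamma_x)^2dx\le Ch^{1-d}.$$
We may therefore let one point tend to $0$. For every $K\ge1$,
$$\operatorname{Lim}\operatorname{Tr}\Psi(G_0-G_{-iK})=0.\tag{4.8}$$

**(e) Strong absorption.** Apply (4.5) to $G=G_{-iK}(\eta)$ and $G'=G_{-iK}(\eta')$, with $f=2r\tilde\chi(\xi)$. Here $\varphi_1=0$, so the last term of (4.5) is absent.

Since $F=2\rho_\varepsilon\tilde\chi$ and $|\eta-\eta'|\le\varepsilon^2$, we have $\mathcal E=\mathcal O(W)$, uniformly for $K\varepsilon\le1$. By (4.1) with $k=KW$,
$$\operatorname{Lim}\operatorname{Tr}\Psi\big(G_{-iK}(\eta)-G_{-iK}(\eta')\big)\le C/K,$$
with $C$ independent of $K$. Combine this with (4.8) and let $K\to\infty$. ∎

## 5. Main results

### 5.1. From determinants to Weyl asymptotics

**Theorem 5.1.** *Let $m>0$, and let $X$ be regular, for instance a bounded Lipschitz domain. Under the non-periodicity condition,*
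$$N(\lambda)=\kappa_0\lambda^{d/m}+\kappa_{1,m}\lambda^{(d-1)/m}+o(\lambda^{(d-1)/m})\qquad(\lambda\to+\infty),\tag{5.1}$$
*with $\kappa_{1,m}$ given by (1.2).*

*Proof.* Fix a model, $b\ge0$, and $0<\tau\le\tau_0$. The operator (2.8) differs from its value at $\eta=0$ by $\mathcal O(\eta w)$. So Theorem 4.2 applies to $\dot{\mathcal R}_\eta$ at each point of (2.9). Proposition 2.4(i) supplies an integrable majorant along the path, and hence
$$\lim_{\eta\to0}\limsup_{h\to0}h^{d-1}|\mathcal R_0(V^\tau)-\mathcal R_\eta(V^\tau)|=0.$$

Theorem 4.2 also extends the first bound of (3.2) to $\eta=0$. Combining (2.10), (3.2) and (3.3),
$$\limsup_{h\to0}\big|h^{d-1}(n(\Omega)-\mathcal W)-\kappa[1/p]\big|\le C\tau.$$
Let $\tau\to0$. By Lemma 2.1 and (1.1), every limit point of $h^{d-1}(N(\lambda)-\kappa_0h^{-d})$ lies in the interval
$$\big[\kappa[1/p_2]-(2\pi)^{-d}\varpi_d\,b\operatorname{Per}X,\ \ \kappa[1/p_1]\big].$$
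Both ends tend to $\kappa_{1,m}$ as $b\to0$. ∎

**Theorem 5.2.** *Let $X$ be regular, and suppose that one of the following holds.*

*(i) $\partial X\subset\{P=0\}$ for a real polynomial $P$ whose homogeneous part of highest degree is not divisible by $x_1^2+\dots+x_d^2$.*

*(ii) $d=2$, and $\partial X$ is contained in finitely many lines and circles.*

*Then the non-periodicity condition holds. Hence (5.1) holds for every $m>0$ with no dynamical assumption.*

The proof is in the Appendix. No convexity is required. In each degree, (i) excludes only a proper linear subspace of polynomials.

**Corollary 5.3.** *Let $0<m<2$, and let $X$ be any bounded Lipschitz domain. For every $q>0$,*
$$\operatorname{Tr}(\lambda-\Lambda_{m,X})_+^q=q\int_0^\lambda(\lambda-\mu)^{q-1}\big(\kappa_0\mu^{d/m}+\kappa_{1,m}\mu^{(d-1)/m}\big)d\mu+o(\lambda^{q+(d-1)/m}).$$

*Proof.* By Theorem 2.5, $B(\lambda)=\lambda^{-(d-1)/m}(N(\lambda)-\kappa_0\lambda^{d/m})$ is bounded on $(0,\infty)$. By [BKS], as $t\to0$,
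$$\operatorname{Tr}e^{-t\Lambda_{m,X}}=c_0|X|\,t^{-d/m}-c_1\operatorname{Per}X\;t^{-(d-1)/m}+o(t^{-(d-1)/m}),$$
with $c_0,c_1$ depending only on $d$ and $m$. Theorem 5.2 for a cube identifies these constants.

Thus the multiplicative convolution of $B-\kappa_{1,m}$ with the kernel $x^{1+(d-1)/m}e^{-x}$ tends to zero. The Mellin transform of this kernel is a Gamma function and has no zeros. Wiener's Tauberian theorem gives the claim. ∎

### 5.2. Discussion

The statement one would most like is (5.1) for every smooth domain, without the non-periodicity condition. For $m=2$ this is Weyl's conjecture, and we have not proved it.

**Problem 5.4.** Prove Theorem 5.2 for all semialgebraic domains. Our argument needs reflection points to stay finite along a generic isotropic line, or the parity used in case (ii).

**Problem 5.5.** Extend Theorems 2.5 and 5.1 to variable metrics, which [I16] allows when the boundary is smooth, and to Neumann conditions.

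## Appendix. Algebraic billiards

*Proof of Theorem 5.2.* In both cases $\partial X\subset\{P=0\}$ with $P$ squarefree. Singular points of this set have surface measure zero, and $\nu$ is parallel to $\nabla P$ almost everywhere on $Y$. So almost every trajectory reflects transversally at nonsingular points.

Write the $j$-th segment of a trajectory as $x_j+t\xi_j$, with $(x_0,\xi_0)=(x,\xi)\in\mathbb R^{2d}$. Let $P_j$ be the irreducible real factor of $P$ that vanishes at the $j$-th reflection point $y_j$. Then
$$y_j=x_{j-1}+t_j\xi_{j-1},\qquad P_j(y_j)=0,$$
$$\xi_j=\xi_{j-1}-2\frac{\xi_{j-1}\cdot\nabla P_j(y_j)}{\nabla P_j(y_j)\cdot\nabla P_j(y_j)}\nabla P_j(y_j),\qquad x_j=y_j-t_j\xi_j.$$
Locally these are analytic and algebraic functions of $(x,\xi)$, and countably many local branches cover all trajectories.

Suppose that periodic points have positive measure. Then for some $k$ and some branch, the identities
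$$\xi_k=\xi,\qquad x_k=x-T\xi$$
hold on a set of positive measure, with $T>0$ the period. By analyticity they hold on an open set, with $T=(x-x_k)\cdot\xi/|\xi|^2$.

The reflection law makes the first variation of the length of the closed polygon $y_1\dots y_k$ vanish. So this length is a constant $l>0$, and
$$T^2H=l^2,\qquad H=\xi\cdot\xi.\tag{A.1}$$
All these functions lie in a finite extension $\mathbb F$ of $\mathbb C(x,\xi)$.

**(i)** Extend to $\mathbb F$ the valuation given by the order of vanishing along an irreducible complex factor of $H$. A bar denotes a residue. We claim that $x_j,\xi_j$ are integral and that their residues have transcendence degree $2d-1$ over $\mathbb C$. This is true for $j=0$. Assume it for $j-1$.

Since $\xi_{j-1}\cdot\xi_{j-1}=H$, the residue $\bar\xi_{j-1}$ is a generic point of a component of the cone $\{H=0\}$. The leading form of $P_j$ does not vanish there. This follows from the hypothesis, and for $d=2$ also from the reality of $P_j$. So the equation for $t_j$ has a unit as its leading coefficient, and $t_j$ and $y_j$ are integral.

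The residues $\bar y_j,\bar\xi_{j-1},\bar t_j$ have transcendence degrees at most $d-1$, $d-1$ and $1$. Together they determine $\bar x_{j-1},\bar\xi_{j-1}$, so all three bounds are attained. In particular $\bar y_j$ is a generic point of $\{P_j=0\}$.

The polynomial $P_j$ has a nonsingular real zero. It is therefore irreducible over $\mathbb C$ and does not divide $\nabla P_j\cdot\nabla P_j$. Hence the reflection matrix is integral, and so are $\xi_j$ and $x_j$.

This matrix is an involution, so $(\bar y_j,\bar\xi_j,\bar t_j)$ again has transcendence degree $2d-1$, and $\bar\xi_j$ is generic on a component of the cone. The equation $P_j(\bar x_j+\bar t_j\bar\xi_j)=0$ then makes $\bar t_j$ algebraic over $\mathbb C(\bar x_j,\bar\xi_j)$. This completes the induction.

Now $T\xi=x-x_k$ is integral, and the coordinates of $\xi$ are units. So $T$ is integral, and $T^2H$ has positive valuation. This contradicts (A.1).

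**(ii)** Identify the plane with $\mathbb C$. Write an oriented line as $\{z(t+ip):t\in\mathbb R\}$ with $|z|=1$. The successive lines $(z_j,p_j)$ are algebraic functions of the initial line $(z,p)$. Put $Q=pz$, and expand these functions as Puiseux series in $z$ with coefficients algebraic over $\mathbb C(Q)$. We claim that $z_j$ and $p_j$ contain only odd integer powers of $z$. This holds for $j=0$.

Reflection in a line preserves this property, and the reflection point is an even series. Indeed, all the formulas are rational and respect the reversal $(z_j,p_j)\mapsto(-z_j,-p_j)$.

For a circle with centre $c$ and radius $R$, put $p'=p_j-(c/z_j-\bar cz_j)/2i$, which is odd. Reflections preserve the area form on lines, so
$$dp'\wedge dz_j/z_j=dp\wedge dz/z=z^{-2}\,dQ\wedge dz.$$
If $p'$ had no pole at $z=0$, the left side would have at most a simple pole. So $p'$ has a pole, and
$$\varsigma=\sqrt{R^2-p'^2}=\pm ip'\sqrt{1-R^2/p'^2}$$
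is an odd Laurent series. The reflection point $y_{j+1}=c+z_j(\varsigma+ip')$ is even. The new direction $z_{j+1}=-z_j(\varsigma+ip')^2/R^2$ is odd, and $p'$ is unchanged by the reflection. This proves the claim.

Each side length $(y_{j+1}-y_j)/z_j$ is therefore odd. The sum of these lengths cannot be the nonzero constant $l$. ∎

## Comments

For $m=2$, Courant [C] proved the remainder estimate $O(h^{1-d}\log(1/h))$. Seeley [S] removed the logarithm for smooth boundaries, and Ivrii [I80] obtained the second term under non-periodicity. Bronstein and Ivrii [BI, I03] lowered the regularity to a Dini-type $C^1$ condition. The estimates for general domains in [La, NS] retain the logarithm when the boundary has dimension $d-1$.

For Lipschitz domains, Frank and Larson [FL] proved two-term asymptotics for Riesz means of every positive order. Theorem 5.1 treats order zero. In the case $d=m=2$, Tang and Wang [TW] recently announced Pólya's inequality for simply connected domains, which sharpens the upper bound of Theorem 2.5 there. Baur [Ba] then expressed the remainder in rectifiable Jordan domains as a sum of eigenphases. Their method is not used here.

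For fractional orders, [I16] is the closest earlier result. Frank and Geisinger [FG] treated Riesz means of order one in $C^{1,\alpha}$ domains, and [BKS] treats the heat trace in Lipschitz domains. For $m<2$ the function $\vartheta[r_m]$ is Kwaśnicki's half-line phase shift [K]. Removing the non-periodicity condition from [I16] is listed as an open problem in [Z].

Non-periodicity was known for convex analytic domains and for polygons; see [SV]. Glutsyuk [G] proved that orbits of odd period have measure zero in the plane under the hypothesis of Theorem 5.2(i). The idea of continuing a family of orbits to isotropic lines is his. The pole in (A.1) is what allows all periods and all dimensions here. Weinreich [We] proved non-periodicity for generic algebraic plane curves.

Among the tools, inequality (2.10) is a version of Pleijel's [P]. The norms in Lemma 2.2 are of the Agmon–Hörmander type, in the Morrey form used by Perthame and Vega [PV]. For smooth domains, the limit at fixed $\eta$ in (3.3) goes back to Widom [Wi].

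## References

[ACV] L. Ambrosio, A. Colesanti, E. Villa, *Outer Minkowski content for some classes of closed sets*, Math. Ann. 342 (2008).

[AFP] L. Ambrosio, N. Fusco, D. Pallara, *Functions of Bounded Variation and Free Discontinuity Problems*, Oxford, 2000.

[Ba] M. Baur, *Exact Weyl formula for rectifiable Jordan domains*, arXiv:2612.01944.

[BI] M. Bronstein, V. Ivrii, *Sharp spectral asymptotics for operators with irregular coefficients I*, Comm. PDE 28 (2003).

[BKS] R. Bañuelos, T. Kulczycki, B. Siudeja, *On the trace of symmetric stable processes on Lipschitz domains*, J. Funct. Anal. 257 (2009).

[BS] A. Böttcher, B. Silbermann, *Analysis of Toeplitz Operators*, 2nd ed., Springer, 2006.

[C] R. Courant, *Über die Eigenwerte bei den Differentialgleichungen der mathematischen Physik*, Math. Z. 7 (1920).

[FG] R. Frank, L. Geisinger, *Refined semiclassical asymptotics for fractional powers of the Laplace operator*, arXiv:1105.5181.

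[FL] R. Frank, S. Larson, *Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains*, arXiv:2407.11808.

[G] A. Glutsyuk, *On odd-periodic orbits in complex planar billiards*, arXiv:1309.1849.

[I80] V. Ivrii, *Second term of the spectral asymptotic expansion of the Laplace–Beltrami operator on manifolds with boundary*, Funct. Anal. Appl. 14 (1980).

[I03] V. Ivrii, *Sharp spectral asymptotics for operators with irregular coefficients II*, Comm. PDE 28 (2003).

[I16] V. Ivrii, *Spectral asymptotics for fractional Laplacians*, arXiv:1603.06364.

[K] M. Kwaśnicki, *Spectral analysis of subordinate Brownian motions on the half-line*, Studia Math. 206 (2011).

[La] M. Lapidus, *Fractal drum, inverse spectral problems for elliptic operators and a partial resolution of the Weyl–Berry conjecture*, Trans. AMS 325 (1991).

[NS] Yu. Netrusov, Yu. Safarov, *Weyl asymptotic formula for the Laplacian on domains with rough boundaries*, arXiv:math/0310093.

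[P] Å. Pleijel, *On a theorem by P. Malliavin*, Israel J. Math. 1 (1963).

[PV] B. Perthame, L. Vega, *Morrey–Campanato estimates for Helmholtz equations*, J. Funct. Anal. 164 (1999).

[S] R. Seeley, *An estimate near the boundary for the spectral function of the Laplace operator*, Amer. J. Math. 102 (1980).

[SV] Yu. Safarov, D. Vassiliev, *The Asymptotic Distribution of Eigenvalues of Partial Differential Operators*, AMS, 1997.

[TW] Q. Tang, Z. Wang, *Strict Dirichlet Pólya inequality for simply connected planar domains*, arXiv:2610.13139.

[V] A. I. Vol'pert, *The spaces BV and quasilinear equations*, Mat. Sb. 73 (1967).

[We] M. Weinreich, *Algebraic billiards in the Fermat hyperbola*, arXiv:2406.16172.

[Wi] H. Widom, *A theorem on translation kernels in $n$ dimensions*, Trans. AMS 94 (1960).

[Z] C. Zhang, *Eigenvalues and eigenfunctions of the fractional Laplacian on the interval*, arXiv:2608.23457.
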